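\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\Cc}{C_{\rm c}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Kinetic maximal regularity with absorbing boundary]{Maximal $L^p$-regularity for the kinetic Fokker--Planck equation with absorbing boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

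\begin{abstract}
We study the equation $\partial_tf+v\cdot\nabla_xf-\Delta_vf=g$ with the absorbing boundary condition. On every convex domain other than the whole space, we prove that it has maximal $L^p$-regularity for $p\in(1,\infty)$ if and only if $p<8/3$. The constant depends only on $p$ and the dimension. This follows from an estimate, valid for all $p\in(1,\infty)$, with powers of a distance to the grazing set as weights.

We also treat variable coefficients and bounded $C^2$-domains. On the latter the estimate holds for $p<8/3$ with a loss of velocity moments. For $5/2\le p<8/3$ it holds without loss exactly when the domain is convex.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The Kolmogorov operator
\[
K:=Y-\Delta_v,\qquad Y:=\partial_t+v\cdot\nabla_x,
\]
is the model for the kinetic Fokker--Planck and Landau equations. On the whole space it has maximal $L^p$-regularity for every $p\in(1,\infty)$, which means that $Yf$ and $\nabla_v^2f$ are controlled by $Kf$ in $L^p$. See \cite{Fo75,BCM96,Bo02,CZ18,DY22}. This estimate is the starting point for variable coefficients and for quasilinear kinetic equations, see \cite{NZ22}.

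On a domain $\OO\subseteq\R^d$ the counterpart of the Dirichlet problem is the absorbing, or zero inflow, problem
\begin{equation}\label{eq:main}
\begin{aligned}
Kf&=g&&\text{in }(0,T)\times\OO\times\R^d,\\
f&=0&&\text{if $t=0$, or if $x\in\partial\OO$ and $v$ points into $\OO$.}
\end{aligned}
\end{equation}
We address the question for which $p$ this problem has maximal $L^p$-regularity. There are two obstacles.
\begin{enumerate}[(i)]
\item \emph{Grazing velocities.} Solutions are singular where $v$ is tangent to $\partial\OO$, even for a flat boundary and smooth data. In particular, the problem cannot be reduced to the whole space by reflection.
\item \emph{Large velocities.} Flattening the boundary produces a drift of size $|v|^2$. Curvature is therefore not a perturbation of lower order, however smooth the domain is.
\end{enumerate}

Weak solutions with inflow conditions were constructed in \cite{Ca98}. H\"older continuity up to the boundary was proved in \cite{HJV14,HJJ18,Si22,Zh24}, and the precise pointwise behaviour at the grazing set is studied in \cite{HLW24,Zh25,KW26}. In one space dimension an $L^2$-theory of strong solutions goes back to Pagani \cite{Pa75}; see \cite{DMR22} for the stationary equation. For specular reflection, Dong, Guo and Yastrzhembskiy \cite{DGY22} obtained $L^p$-estimates with velocity weights on smooth domains by a mirror extension. To the best of our knowledge, the range of $p$ for \eqref{eq:main} has not been determined even on the half-space, and on curved domains no estimate without loss in $v$ was known for any $p$.

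Our method comes from the work of Lindemulder, Lorist, Roodenburg and Veraar \cite{LLRV} on the Laplacian on the half-space, which continues \cite{Kr99,LV20}. There, each derivative is paid for by a power of the distance to the boundary, and commutators are absorbed by Hardy's inequality. Weights outside the Muckenhoupt class are reached by a Schur-type estimate for the time-integrated Dirichlet heat kernel, which exploits that this kernel vanishes at the boundary. We carry this scheme over to \eqref{eq:main}, with a distance $\rho$ to the grazing set in place of the distance to the boundary. The vanishing of the kernel is now needed already for the unweighted $L^2$-estimate, because the Hardy weight $\rho^{-2p}$ is not locally integrable for $p\ge2$. The new ingredients are the following.
\begin{enumerate}[(i)]
\item We define $\rho$ through all half-spaces containing $\OO$. This needs no boundary regularity and is compatible with the Galilean invariance.
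\item We prove that $\{\rho<r\}$ has the volume of a neighbourhood of a set of codimension four, uniformly over all convex domains, velocities and scales.
\item We show that, at scales below $\rho$, solutions continue across the boundary as solutions of the free equation.
\end{enumerate}
Other weights vanishing at the grazing set are well established for the Boltzmann equation, where convexity also plays a decisive role, see \cite{GKTT17,Ki11}.

\subsection{Main results}
Let $U=D\times\R^d$ with $D\subseteq\R^{1+d}$ open. A \emph{line} is a curve $s\mapsto(t+s,x+sv,v)$. The lines are parametrised by $(x-tv,v)\in\R^{2d}$. A \emph{chord} is a connected component of the intersection of a line with $U$. If $f,Yf\in L^1_{\rm loc}(U)$, then $f$ has a version that is locally absolutely continuous on the chords of almost every line. We say that $f$ has \emph{zero inflow} if, on almost every line, $f$ tends to zero at the initial point of each chord that has one. If $D$ is bounded in time, we set
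\[
S^p_0(U):=\{f:\ f,\,Yf,\,\nabla_v^2f\in L^p(U)\text{ and $f$ has zero inflow}\}.
\]
For $U_T:=(0,T)\times\OO\times\R^d$ with $T\in(0,\infty)$, this space encodes both the initial and the boundary condition in \eqref{eq:main}. For $y\in\R^d$ we write $f^y(t,x,v):=f(t,x+y,v)$ and $U^y:=\{(t,x,v)\in U:(t,x+y,v)\in U\}$.

\begin{theorem}[Maximal regularity on convex domains]\label{thm:convex}
Let $p\in(1,\frac83)$ and let $\OO\subseteq\R^d$ be open and convex. For every $g\in L^p(U_T)$ there is a unique $f\in S^p_0(U_T)$ with $Kf=g$. It satisfies
\[
\|Yf\|_{L^p(U_T)}+\|\nabla_v^2f\|_{L^p(U_T)}+\sup_{y\ne0}|y|^{-\frac23}\|f^y-f\|_{L^p(U_T^y)}\le C\|g\|_{L^p(U_T)},
\]
where $C$ depends only on $d$ and $p$.
\end{theorem}

This is a kinetic analogue of the $W^{2,p}$-estimate of Adolfsson and Fromm \cite{Ad93,Fr93} for the Dirichlet Laplacian on convex domains, which holds for $p\in(1,2]$.

Theorem \ref{thm:convex} is derived from a weighted result. Let $\emptyset\neq\OO\ne\R^d$ be open and convex. Let $\LL$ be the set of affine functions $\ell(x)=n_\ell\cdot x+b_\ell$ with $|n_\ell|=1$ that are positive on $\OO$, and define
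\begin{equation}\label{eq:rho}
\rho(t,x,v):=\inf_{\ell\in\LL}\max\big\{|\ell(x)|^{\frac13},\,|n_\ell\cdot v|\big\}.
\end{equation}
On the half-space $\R^d_+=\{x_1>0\}$ this is $\max\{x_1^{1/3},|v_1|\}$. Put $U:=\R\times\OO\times\R^d$ and denote the norm of $L^p(U,\rho^\gamma)$ by $\|\cdot\|_{p,\gamma}$. Let $\mathbb S^p_\gamma$ be the space of functions on $U$ with zero inflow and
\[
\|f\|_{\mathbb S^p_\gamma}:=\|\rho^{-2}f\|_{p,\gamma}+\|\rho^{-1}\nabla_vf\|_{p,\gamma}+\|\nabla_v^2f\|_{p,\gamma}+\|Yf\|_{p,\gamma}<\infty .
\]

\begin{theorem}[Weighted maximal regularity]\label{thm:weighted}
Let $\emptyset\neq\OO\ne\R^d$ be open and convex, let $p\in(1,\infty)$ and assume that
\begin{equation}\label{eq:range}
\tfrac32p-4<\gamma<\tfrac92p-4 .
\end{equation}
Then $K\colon\mathbb S^p_\gamma\to L^p(U,\rho^\gamma)$ is an isomorphism. The norm of its inverse is bounded in terms of $d$, $p$ and $\gamma$ only.
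\end{theorem}

Convexity can be dropped at the price of velocity moments. Here and below, domains are connected.

\begin{theorem}[Non-convex domains]\label{thm:C2}
Let $p\in(1,\frac83)$, let $\OO$ be a bounded $C^2$-domain and put $m(v):=(1+|v|^2)^2$. If $mg\in L^p(U_T)$, then there is a unique $f\in S_0^p(U_T)$ with $Kf=g$, and
\[
\|Yf\|_{L^p(U_T)}+\|\nabla_v^2f\|_{L^p(U_T)}+\|mf\|_{L^p(U_T)}\le C\|mg\|_{L^p(U_T)},
\]
where $C$ depends only on $d$, $p$, $T$ and $\OO$.
\end{theorem}

\begin{theorem}[Optimality]\label{thm:sharp}
Let $\emptyset\ne\OO\ne\R^d$ be open and $p<\infty$.
\begin{enumerate}[(i)]
\item\label{it:sharp1} If $\OO$ is convex or a $C^2$-domain and $p\ge\frac83$, then there is a $g\in L^p(U_T)$, supported in $\{|v|\le1\}$, for which $Kf=g$ has no solution in $S^p_0(U_T)$.
\item\label{it:sharp2} If $\OO$ is a non-convex $C^2$-domain and $p\ge\frac52$, then there is a $g\in L^p(U_T)$ for which $Kf=g$ has no solution in $S^p_0(U_T)$.
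\end{enumerate}
In particular, for $p\in[\frac52,\frac83)$ and a $C^2$-domain $\OO$, the map $K\colon S^p_0(U_T)\to L^p(U_T)$ is bijective if and only if $\OO$ is convex.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}[(i)]
\item Unique solvability in Theorem \ref{thm:convex} extends to variable coefficients, see Corollary \ref{cor:coeff}.
\item On the half-space, the Muckenhoupt range for $\rho^\gamma$ is $-4<\gamma<4p-4$, which the upper bound in \eqref{eq:range} exceeds. The estimate for the solution operator fails there for every $\gamma$ outside \eqref{eq:range}, see Remark \ref{rem:range}.
\item We do not know whether the loss of moments in Theorem \ref{thm:C2} can be avoided for $p<\frac52$, and we do not claim that the power in $m$ is optimal.
\end{enumerate}
\end{remark}

\subsection{Outline}
Section \ref{sec:prelim} contains an energy inequality and the known results that we use. The geometry of $\rho$ is studied in Section \ref{sec:rho}, and a Hardy inequality for the Green operator is proved in Section \ref{sec:hardy}. Theorems \ref{thm:convex} and \ref{thm:weighted} follow in Section \ref{sec:MR}. Variable coefficients and Theorem \ref{thm:C2} are the subject of Section \ref{sec:pert}, and Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp}.

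\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
All functions are real-valued. We write $x=(x_1,\tilde x)$ and $v=(v_1,\tilde v)$. For $z=(t,x,v)$, $\zeta=(s,\xi,\eta)$ and $r>0$ let
\[
z\circ\zeta:=(t+s,x+\xi+sv,v+\eta),\quad \delta_r\zeta:=(r^2s,r^3\xi,r\eta),\quad
[\zeta]:=\max\{|s|^{\frac12},|\xi|^{\frac13},|\eta|\}.
\]
Then $(\R^{1+2d},\circ)$ is a group, and translations and inversion preserve Lebesgue measure. One checks that $[z\circ\zeta]\le[z]+[\zeta]$ and $[\zeta^{-1}]\le2[\zeta]$. The operators $\nabla_v$, $Y$ and $\nabla_x$ commute with left translations and are homogeneous of degree $1$, $2$ and $3$ under $\delta_r$. The cylinder $Q_r(z):=\{z\circ\zeta:[\zeta]<r\}$ has measure $c_dr^{4d+2}$. It is the product of a set in $(t,x)$ and a ball of radius $r$ in the velocity variable.

Up to Section \ref{sec:MR}, the constants implicit in $\lesssim$ and $\eqsim$ depend only on $d$ and the exponents involved, never on $\OO$.

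\subsection{Functions with zero inflow}
Let $U=D\times\R^d$ with $D\subseteq I\times\R^d$ open and $I$ a bounded interval. Put $t_U(z):=\inf\{s\ge0:(t-s,x-sv,v)\notin U\}$. Given $h\in L^p(U)$, a function $f$ has zero inflow and satisfies $Yf=h$ if and only if
\begin{equation}\label{eq:J}
f(z)=\int_0^{t_U(z)}h(t-s,x-sv,v)\dd s\qquad\text{for almost all }z\in U.
\end{equation}
In this case $\|f\|_p\le|I|\,\|h\|_p$. Hence $S^p_0(U)$ is a reflexive Banach space with the norm $\|Yf\|_p+\|\nabla_v^2f\|_p$. By interpolation in $v$, this norm also controls $\|\nabla_vf\|_p$.

\begin{lemma}[Energy inequality]\label{lem:energy}
Let $p\in(1,\infty)$, $f\in S^p_0(U)$ and $\mu\ge0$. Let $\omega=\omega(v)>0$ be bounded and Lipschitz with $|\nabla\omega|\le M\omega$. Then
\[
\int_U(Kf)|f|^{p-2}f\,\omega e^{-\mu t}\ge\int_{\{f\neq0\}}\Big[\Big(\frac\mu p-\frac{M^2}{2(p-1)}\Big)|f|^p+\frac{p-1}2|f|^{p-2}|\nabla_vf|^2\Big]\omega e^{-\mu t}.
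\]
In particular, if $|Kf|\le C(|f|+|\nabla_vf|)$ for some $C$, then $f=0$.
\end{lemma}
\begin{proof}
Integration along chords gives $\int_UY(|f|^p\omega e^{-\mu t})\ge0$, which produces the term with $\mu/p$. For $u\in W^{2,p}(\R^d)$ we have
\[
-\int(\Delta u)|u|^{p-2}u\,\omega\ge(p-1)\int_{\{u\ne0\}}|u|^{p-2}|\nabla u|^2\omega-M\int|u|^{p-1}|\nabla u|\,\omega .
\]
For $u\in\Cc^\infty$ this follows by testing with $(u^2+\eps)^{\frac p2-1}u\omega$ and letting $\eps\downarrow0$. The general case follows by approximation and Fatou's lemma. Young's inequality now yields the estimate. For the last assertion take $\omega=1$ and $\mu$ large, and use Young's inequality again.
\end{proof}

\subsection{The Kolmogorov diffusion}
Let $B$ be a Brownian motion in $\R^d$. The diffusion with generator $-K$ started at $z=(t,x,v)$ is
\[
Z_s=(t-s,X_s,V_s):=z\circ\Big(-s,\,-\sqrt2\int_0^sB_\theta\dd\theta,\,\sqrt2B_s\Big).
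\]
Since $(\int_0^1B_\theta\dd\theta,B_1)$ is a non-degenerate Gaussian vector, scaling shows that the density of $(X_s,V_s)$ at $(x',v')$ is at most
\begin{equation}\label{eq:gauss}
Cs^{-2d}\exp\big(-c\,[z^{-1}\circ z']^2/s\big),\qquad z'=(t-s,x',v').
\end{equation}
We define $\Gamma g(z):=\E_z\int_0^\infty g(Z_s)\dd s$, so that $K\Gamma g=g$. The map $z\mapsto Z_s$ preserves Lebesgue measure. Thus, if $g$ is supported in $I\times\R^{2d}$, then
\begin{equation}\label{eq:strip}
\|\Gamma g\|_{L^p(I\times\R^{2d})}\le|I|\,\|g\|_p .
\end{equation}

We rely on the following two results. The first is usually stated with $\|(-\Delta_x)^{1/3}\Gamma g\|_p$, which dominates the difference quotient below.

\begin{theorem}[\cite{Fo75,Bo02,CZ18,DY22}]\label{thm:whole}
Let $p\in(1,\infty)$ and let $g\in L^p(\R^{1+2d})$ have compact support. Then for all $y\neq0$
\[
\|\nabla_v^2\Gamma g\|_p+|y|^{-\frac23}\|(\Gamma g)^y-\Gamma g\|_p\lesssim\|g\|_p .
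\]
\end{theorem}

\begin{theorem}[\cite{Mc63,Si92,IW94}]\label{thm:persist}
For a one-dimensional Brownian motion $W$ there is a $C>0$ such that
\[
\PP\Big(1+s+\sqrt2\int_0^sW_\theta\dd\theta>0\text{ for all }s\in[0,S]\Big)\le CS^{-\frac14},\qquad S>0.
\]
\end{theorem}

We also need a standard fact about $K$-harmonic functions.

\begin{lemma}\label{lem:harmonic}
Let $\sigma$ be the exit time of $Z$ from $Q=Q_{5r}(z_0)$, let $\varphi$ be a bounded Borel function and put $u(z):=\E_z\varphi(Z_\sigma)$. Then $u$ agrees almost everywhere in $Q$ with a smooth solution of $Ku=0$, and
\[
r^2\|\nabla_v^2u\|_{L^p(Q_{4r}(z_0))}+r^3\|\nabla_xu\|_{L^p(Q_{4r}(z_0))}\lesssim\|u\|_{L^p(Q)} .
\]
\end{lemma}
\begin{proof}
By the Markov property, $|\E_zu(Z_s)-u(z)|\le2\|\varphi\|_\infty\PP_z(\sigma\le s)$. This is $o(s)$ as $s\downarrow0$, locally uniformly in $Q$. Dividing by $s$ and integrating against a test function gives $Ku=0$ in the sense of distributions. Since $K$ is hypoelliptic \cite{Ho67}, all distributional solutions are smooth. The estimate follows from the closed graph theorem if $z_0=0$ and $r=1$, and in general by translation and scaling.
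\end{proof}

\section{The distance to the grazing set}\label{sec:rho}
In Sections \ref{sec:rho}--\ref{sec:MR}, the set $\emptyset\ne\OO\ne\R^d$ is open and convex, and $U=\R\times\OO\times\R^d$. On $\OO$ we have $\ell\ge\operatorname{dist}(\cdot,\partial\OO)$ for all $\ell\in\LL$. Together with the separation theorem this gives
\begin{equation}\label{eq:sep}
\OO=\big\{x:\ \inf\nolimits_{\ell\in\LL}\ell(x)>0\big\}.
\end{equation}
Formula \eqref{eq:rho} defines $\rho$ on all of $\R^{1+2d}$. It is independent of $t$ and even in $v$.

\begin{lemma}\label{lem:slow}
For all $z,\zeta\in\R^{1+2d}$ we have
\[
\rho(z)-2[\zeta]\le\rho(z\circ\zeta)\le\rho(z)+[\zeta].
\]
In particular, $\rho$ is continuous. Moreover, $\rho>0$ on every line that meets $U$.
\end{lemma}
\begin{proof}
Let $|\ell(x)|\le a^3$, $|n_\ell\cdot v|\le a$ and $b=[\zeta]$. Then $|\ell(x+\xi+sv)|\le a^3+b^3+ab^2\le(a+b)^3$ and $|n_\ell\cdot(v+\eta)|\le a+b$. This proves the upper bound. Applying it to $z\circ\zeta$ and $\zeta^{-1}$ gives the lower bound. If $x+sv\in\OO$, then the same computation shows that $0<\operatorname{dist}(x+sv,\partial\OO)\le\rho(z)^3+|s|\rho(z)$.
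\end{proof}

The next estimate is the main geometric input. It rests on the monotonicity of the slope of a convex function along a line.

\begin{proposition}[Volume of the grazing region]\label{prop:volume}
For $z_0\in\R^{1+2d}$ and $0<r\le R$ we have
\[
|\{z\in U\cap Q_R(z_0):\rho(z)<r\}|\lesssim r^4R^{4d-2}.
\]
Consequently, for $\theta\in(0,4)$,
\begin{equation}\label{eq:integrable}
\int_{U\cap Q_R(z_0)}\rho^{-\theta}\lesssim R^{4d+2-\theta}.
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $t_0=0$. For each $z$ in the set there is an $\ell\in\LL$ with $0<\ell(x)<r^3$ and $|n_\ell\cdot v|<r$. Some coordinate of $n_\ell$ has modulus at least $d^{-1/2}$. We split the set into $2d$ parts accordingly. By symmetry it suffices to treat the part where $\ell$ can be taken from $\LL':=\{\ell\in\LL:(n_\ell)_1\ge d^{-1/2}\}$.

For $\ell\in\LL'$ write $\ell(x)=(n_\ell)_1(x_1-\phi_\ell(\tilde x))$, where $\phi_\ell$ is affine and $|\nabla\phi_\ell|\le\sqrt d$. The function $\phi:=\sup_{\ell\in\LL'}\phi_\ell$ satisfies $\phi(\tilde x)\le x_1$ on $\OO$, so it is finite and convex on $\R^{d-1}$. With $\eps:=\sqrt d\,r$, we have for $z$ and $\ell$ as above
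\begin{equation}\label{eq:vol1}
\phi_\ell(\tilde x)\le\phi(\tilde x)\le x_1\le\phi_\ell(\tilde x)+\eps r^2,\qquad|v_1-\nabla\phi_\ell\cdot\tilde v|\le\eps .
\end{equation}
It follows that
\begin{equation}\label{eq:vol2}
\phi(\tilde x\pm r^2\tilde v)\ge\phi_\ell(\tilde x)\pm r^2\nabla\phi_\ell\cdot\tilde v\ge\phi(\tilde x)\pm r^2v_1-2\eps r^2 .
\end{equation}

We replace the variable $\tilde x$ by $\tilde y:=\tilde x-t\tilde v$. On $Q_R(z_0)$ we have $|\tilde y-\tilde x_0|<2R^3$ and $|\tilde v-\tilde v_0|<R$, so $(\tilde y,\tilde v)$ ranges over a set of measure $\lesssim R^{4d-4}$. Fix $(\tilde y,\tilde v)$. By convexity,
\[
q(t):=r^{-2}\big(\phi(\tilde y+(t+r^2)\tilde v)-\phi(\tilde y+t\tilde v)\big)
\]
is non-decreasing, and \eqref{eq:vol2} says that
\[
q(t-r^2)-2\eps\le v_1\le q(t)+2\eps .
\]
Here $|t|<R^2$ and $v_1$ lies in a fixed interval of length $2R$. The pairs $(t,v_1)$ with $v_1\in[q(t-r^2)-2\eps,q(t-r^2)]\cup[q(t),q(t)+2\eps]$ have measure at most $8\eps R^2$. The other pairs satisfy $q(t-r^2)<v_1<q(t)$. For fixed $v_1$, monotonicity confines such $t$ to an interval of length $r^2$, so these pairs have measure at most $2Rr^2$. Hence $(t,v_1)$ ranges over a set of measure $\lesssim rR^2$.

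Finally, by \eqref{eq:vol1}, $x_1$ lies in $[\phi(\tilde x),\phi(\tilde x)+\eps r^2]$. Fubini's theorem gives the bound $R^{4d-4}\cdot rR^2\cdot r^3$. Summation over $r=2^{-j}R$ yields \eqref{eq:integrable}.
\end{proof}

\section{A Hardy inequality for the Green operator}\label{sec:hardy}
Let $\tau:=\inf\{s\ge0:X_s\notin\OO\}$ and define the Green operator by
\[
Gg(z):=\E_z\int_0^\tau g(Z_s)\dd s .
\]
The goal of this section is the following estimate.

\begin{theorem}[Hardy inequality]\label{thm:hardy}
Let $p\in(1,\infty)$ and assume \eqref{eq:range}. Then
\[
\|\rho^{-2}Gg\|_{p,\gamma}\lesssim\|g\|_{p,\gamma},\qquad g\in L^p(U,\rho^\gamma).
\]
\end{theorem}

\subsection{Kernel estimates}
We first show that the kernel of $G$ vanishes at the grazing set in both variables. The splitting of the semigroup into three factors is a familiar device for Dirichlet heat kernels, see, e.g., \cite{BGR10}.

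\begin{lemma}\label{lem:green}
Let $\beta\in(0,\frac12)$. Then $|Gg(z)|\lesssim\int_U\GG_\beta(z,z')|g(z')|\dd z'$ for $z\in U$, where
\[
\GG_\beta(z,z'):=R^{-4d}\Big(1\wedge\frac{\rho(z)}R\Big)^\beta\Big(1\wedge\frac{\rho(z')}R\Big)^\beta,\qquad R=[z^{-1}\circ z'] .
\]
\end{lemma}
\begin{proof}
Let $P_s\varphi(x,v):=\E_z[\varphi(X_s,V_s)\one_{\{\tau>s\}}]$. This is a semigroup, and
\[
Gg(z)=\int_0^\infty P_s[g(t-s,\cdot)](x,v)\dd s .
\]
Put $\pi_s:=1\wedge(\rho/\sqrt s)$. If $r>\rho(z)$, choose $\ell\in\LL$ with $\ell(x)<r^3$ and $|n_\ell\cdot v|<r$. Before time $\tau$ we have
\[
0<\ell(X_s)\le r^3+rs+\sqrt2\int_0^s(-n_\ell\cdot B_\theta)\dd\theta .
\]
Brownian scaling and Theorem \ref{thm:persist} give $P_s\one\lesssim\pi_s^{1/2}$.

Suppose that $(x,v)$ is distributed according to Lebesgue measure on $\R^{2d}$. Then the path $(X_{s-\theta},-V_{s-\theta})_{\theta\in[0,s]}$ has the same law as $(X_\theta,V_\theta)_{\theta\in[0,s]}$. Indeed, Brownian motion is symmetric and reversible with respect to Lebesgue measure, and given $V$ the point $X_s$ is a translate of $x$. The event $\{\tau>s\}$ is invariant under this reversal. Thus for $\varphi\ge0$
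\[
\int P_s\varphi=\int\varphi(x,v)\,P_s\one(x,-v)\dd x\dd v\lesssim\int\varphi\,\pi_s^{1/2}.
\]
By \eqref{eq:gauss} we also have $\|P_s\|_{L^1\to L^\infty}\lesssim s^{-2d}$. Writing $P_s=P_{s/3}P_{s/3}P_{s/3}$, we obtain
\[
P_s\varphi(x,v)\lesssim s^{-2d}\pi_s(z)^{\frac12}\int\varphi\,\pi_s^{1/2}.
\]
So the kernel of $P_s$ is bounded both by a multiple of $s^{-2d}\pi_s(z)^{1/2}\pi_s(z')^{1/2}$ and by \eqref{eq:gauss}. The geometric mean with exponents $2\beta$ and $1-2\beta$ is a multiple of
\[
s^{-2d}e^{-c(1-2\beta)R^2/s}\,\pi_s(z)^\beta\pi_s(z')^\beta .
\]
Since $R\ge\sqrt s$, we have $\pi_s\le(R/\sqrt s)(1\wedge(\rho/R))$. The exponential absorbs all powers of $R^2/s$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:schur}
Let $\beta\in(0,\frac12)$ and $a\in(-2-\beta,\beta)$. Then for $z\in U$
\[
\int_U\big(\GG_\beta(z,z')+\GG_\beta(z',z)\big)\rho(z')^{a-2}\dd z'\lesssim\rho(z)^a .
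\]
\end{lemma}
\begin{proof}
As $[\zeta^{-1}]\eqsim[\zeta]$, the two kernels are comparable. On $Q_{\rho(z)/4}(z)$ we have $\rho(z')\eqsim\rho(z)$ by Lemma \ref{lem:slow}. This region contributes
\[
\lesssim\rho(z)^{a-2}\int_{[\zeta]<\rho(z)}[\zeta]^{-4d}\dd\zeta\lesssim\rho(z)^a .
\]
Now let $R=2^{j-2}\rho(z)$ with $j\ge0$. Since $2-a-\beta\in(0,4)$, estimate \eqref{eq:integrable} shows that $Q_{2R}(z)\setminus Q_R(z)$ contributes
\[
\lesssim R^{-4d-2\beta}\rho(z)^\beta\int_{U\cap Q_{2R}(z)}\rho^{a-2+\beta}\lesssim\rho(z)^\beta R^{a-\beta}.
\]
Because $a<\beta$, the sum over $j$ is $\lesssim\rho(z)^a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hardy}}
When $a$ and $b$ run through $(-\frac52,\frac12)$, the number $b+(2-a)(p-1)$ runs through the interval \eqref{eq:range}. Choose $a,b$ such that it equals $\gamma$, and then $\beta\in(0,\frac12)$ with $a,b\in(-2-\beta,\beta)$. H\"older's inequality and Lemmas \ref{lem:green} and \ref{lem:schur} give
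\[
|Gg(z)|^p\lesssim\rho(z)^{a(p-1)}\int_U\GG_\beta(z,z')\,\rho(z')^{(2-a)(p-1)}|g(z')|^p\dd z' .
\]
We multiply by $\rho(z)^{\gamma-2p}$ and integrate over $U$. Since $\gamma-2p+a(p-1)=b-2$, Lemma \ref{lem:schur} with exponent $b$ yields
\[
\|\rho^{-2}Gg\|_{p,\gamma}^p\lesssim\int_U\rho^{b+(2-a)(p-1)}|g|^p=\|g\|_{p,\gamma}^p .
\]
This proves the theorem.\qed

\section{Maximal regularity on convex domains}\label{sec:MR}
We now prove Theorems \ref{thm:convex} and \ref{thm:weighted}. We first estimate $Gg$ on cylinders of radius comparable to $\rho$. The error made by localising is then absorbed by Theorem \ref{thm:hardy}.

\subsection{Estimates away from the grazing set}
A cylinder of radius comparable to $\rho$ may meet both the incoming and the outgoing boundary, and these may have corners. What matters is that a path cannot leave $\OO$ and return to it within the cylinder.

\begin{proposition}\label{prop:local}
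Let $p\in(1,\infty)$, $g\in\Cc^\infty(U)$ and $f:=Gg$. Up to a null set, $f$ is a smooth solution of $Kf=g$ in $U$ with zero inflow. Let $z_0\in U$, $r:=\rho(z_0)/20$ and $Q_a:=Q_a(z_0)$. Then for $0<|y|\le r^3$
\begin{multline*}
\|\nabla_v^2f\|_{L^p(U\cap Q_r)}+r^{-1}\|\nabla_vf\|_{L^p(U\cap Q_r)}+|y|^{-\frac23}\|f^y-f\|_{L^p(U^y\cap Q_r)}\\
\lesssim\|g\|_{L^p(U\cap Q_{5r})}+r^{-2}\|f\|_{L^p(U\cap Q_{5r})} .
\end{multline*}
\end{proposition}
\begin{proof}
We extend the bounded functions $f$ and $g$ by zero. Write $\rho_0:=\rho(z_0)$ and $Q:=Q_{5r}=Q_{\rho_0/4}$, and let $\sigma$ be the exit time of $Z$ from $Q$.

\emph{Step 1: splitting the boundary.} Put
\[
\LL_\pm:=\{\ell\in\LL:\pm n_\ell\cdot v_0\ge\rho_0\},\qquad\OO_\pm:=\big\{x:\inf\nolimits_{\ell\in\LL_\pm}\ell(x)>0\big\},
\]
with $\inf\emptyset=\infty$. The sets $\OO_\pm$ are open and convex. Every other $\ell\in\LL$ satisfies $|n_\ell\cdot v_0|<\rho_0$, and hence $\ell(x_0)\ge\rho_0^3$ by \eqref{eq:rho}. For such $\ell$ and $(t,x,v)\in\overline Q$ we get $\ell(x)\ge(1-\frac1{64}-\frac1{16})\rho_0^3$. In view of \eqref{eq:sep},
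\begin{equation}\label{eq:split}
x\in\OO\iff x\in\OO_+\cap\OO_-,\qquad(t,x,v)\in\overline Q .
\end{equation}
Let $z\in Q$. On $[0,\sigma]$ we have $|V_s-v_0|\le\rho_0/4$. So $\frac{\rm d}{{\rm d}s}\ell(X_s)=-n_\ell\cdot V_s$ is negative for $\ell\in\LL_+$ and positive for $\ell\in\LL_-$. We conclude that
\begin{equation}\label{eq:noreturn}
\text{during $[0,\sigma]$ the path $X$ can neither enter $\OO_+$ nor leave $\OO_-$.}
\end{equation}

\emph{Step 2: continuation across the boundary.} For $z\in Q$ define
\[
F(z):=\E_z\Big[\int_0^\sigma g(Z_s)\dd s+f(Z_\sigma)\Big]=\Gamma g(z)+\E_z\big[(f-\Gamma g)(Z_\sigma)\big].
\]
If $x\notin\OO_+$, then $F(z)=0$ by \eqref{eq:noreturn}. If $x\in\OO$ and $\tau\le\sigma$, then \eqref{eq:split} and \eqref{eq:noreturn} show that $X_s\notin\OO_+$ for $s\in[\tau,\sigma]$. In that case $g(Z_s)=0$ on $[\tau,\sigma]$ and $f(Z_\sigma)=0$. The strong Markov property therefore gives $F=f$ on $U\cap Q$.

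By Lemma \ref{lem:harmonic}, after a change on a null set, $F$ is smooth and $KF=g$ in $Q$. As $z_0$ was arbitrary, $f$ has a smooth version that solves $Kf=g$ in $U$, and we use this version from now on. The complement of $\OO_+$ is a union of closed half-spaces, so $F$ and all its derivatives vanish on $Q\cap\{x\notin\OO_+\}$.

Let $z_*$ be the initial point of a chord. Then $\rho(z_*)>0$ by Lemma \ref{lem:slow}. If we choose $z_0$ on this chord and close to $z_*$, then $z_*\in Q$. Since $x_*=x_0-sv_0$ for some $s>0$, we have $x_*\in\OO_-\setminus\OO$. Hence $x_*\notin\OO_+$ and $F(z_*)=0$. Thus $f$ has zero inflow.

\emph{Step 3: comparison with the whole space.} Let $\chi\in\Cc^\infty(Q_{4r})$ and $h:=\one_UK(\chi F)$. By It\^o's formula,
\[
\chi F(z)=\E_z\int_0^\sigma K(\chi F)(Z_s)\dd s .
\]
If $z\in U\cap Q$, then $X$ stays in $\OO_-$ up to time $\sigma$. Moreover, $K(\chi F)=h$ on $Q\cap\{x\in\OO_-\}$ by \eqref{eq:split} and Step 2. Therefore
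\begin{equation}\label{eq:repr}
\chi f=\Gamma h-u\quad\text{on }U\cap Q,\qquad u(z):=\E_z\big[\Gamma h(Z_\sigma)\big].
\end{equation}
We have $|u|\le\Gamma|h|$, so $\|u\|_{L^p(Q)}\lesssim r^2\|h\|_p$ by \eqref{eq:strip}. Theorem \ref{thm:whole} and Lemma \ref{lem:harmonic} now give
\begin{equation}\label{eq:localCZ}
\|\nabla_v^2(\chi f)\|_{L^p(U)}\lesssim\|h\|_p=\|\chi g+fK\chi-2\nabla_v\chi\cdot\nabla_vf\|_{L^p(U)} .
\end{equation}

\emph{Step 4: absorption.} Let $N(a):=\|\nabla_v^2f\|_{L^p(U\cap Q_a)}$, which is finite for $a\le4r$ by Step 2. For $3r\le a<b\le4r$ choose $\chi\in\Cc^\infty(Q_b)$ with $0\le\chi\le1$, $\chi=1$ on $Q_a$ and $|\nabla_v\chi|^2+|K\chi|\lesssim(b-a)^{-2}$. The non-empty $v$-sections of $U\cap Q_b$ are balls of radius $b$, so
\[
\|\nabla_vf\|_{L^p(U\cap Q_b)}\lesssim\eps N(b)+\eps^{-1}\|f\|_{L^p(U\cap Q_b)},\qquad0<\eps\le b .
\]
We insert this in \eqref{eq:localCZ}, with $\eps$ a small multiple of $b-a$, and obtain
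\[
N(a)\le\tfrac12N(b)+C\|g\|_{L^p(U\cap Q)}+C(b-a)^{-2}\|f\|_{L^p(U\cap Q)} .
\]
The usual iteration \cite[Lemma 6.1]{Gi03} yields
\[
N(3r)+r^{-1}\|\nabla_vf\|_{L^p(U\cap Q_{3r})}\lesssim\|g\|_{L^p(U\cap Q)}+r^{-2}\|f\|_{L^p(U\cap Q)}=:A .
\]
Finally, take such a cut-off $\chi$ with $a=2r$ and $b=3r$. Then $\|h\|_p\lesssim A$. A translation of $x$ by at most $r^3$ maps $Q_r$ into $Q_{2r}$. So \eqref{eq:repr}, Theorem \ref{thm:whole} and Lemma \ref{lem:harmonic} give
\[
\|f^y-f\|_{L^p(U^y\cap Q_r)}\lesssim\big(|y|^{\frac23}+|y|r^{-1}\big)\|h\|_p\lesssim|y|^{\frac23}A .\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{thm:convex} and \ref{thm:weighted}}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
\emph{Step 1: existence.} Choose a maximal family of points $z_j\in U$ for which the cylinders $Q_{\rho(z_j)/100}(z_j)$ are disjoint, and put $r_j:=\rho(z_j)/20$. By maximality, for each $z\in U$ there is a $j$ with
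\[
[z_j^{-1}\circ z]\le\tfrac1{100}\big(\rho(z_j)+2\rho(z)\big).
\]
Lemma \ref{lem:slow} then gives $\rho(z)<2\rho(z_j)$, and hence $z\in Q_{r_j}(z_j)$. The same lemma gives $\rho\eqsim r_j$ on $Q_{5r_j}(z_j)$. Comparing volumes, we see that these larger cylinders have bounded overlap.

Let $g\in\Cc^\infty(U)$ and $f=Gg$. We raise the estimate of Proposition \ref{prop:local} at $z_j$ to the power $p$, multiply by $r_j^\gamma$ and sum over $j$. Together with $Yf=g+\Delta_vf$ and Theorem \ref{thm:hardy}, this gives
\[
\|f\|_{\mathbb S^p_\gamma}\lesssim\|g\|_{p,\gamma}+\|\rho^{-2}f\|_{p,\gamma}\lesssim\|g\|_{p,\gamma}.
\]
By Lemma \ref{lem:slow}, $\rho$ is bounded above and away from zero on each bounded part of a chord. So a Cauchy sequence in $\mathbb S^p_\gamma$ has a subsequence that converges in $W^{1,p}$ of these parts, for almost every line. Zero inflow is thus preserved in the limit, and $\mathbb S^p_\gamma$ is complete. By density, $G\colon L^p(U,\rho^\gamma)\to\mathbb S^p_\gamma$ is a bounded right inverse of $K$.

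\emph{Step 2: uniqueness.} Let $f\in\mathbb S^p_\gamma$ with $Kf=0$, and let $\psi\in\Cc^\infty(U)$. Define $\gamma'$ by $\frac\gamma p+\frac{\gamma'}{p'}=2$. Condition \eqref{eq:range} means that $\frac{\gamma+4}p\in(\frac32,\frac92)$. Since $\frac{\gamma'+4}{p'}=6-\frac{\gamma+4}p$, it also holds for $(p',\gamma')$.

The reflection $(t,x,v)\mapsto(-t,x,-v)$ preserves $U$ and $\rho$ and turns $Y$ into $-Y$. Step 1 therefore provides a solution $f^*$ of $-Yf^*-\Delta_vf^*=\psi$ that has finite $\mathbb S^{p'}_{\gamma'}$-norm and vanishes at the final points of the chords. With $W:=f\nabla_vf^*-f^*\nabla_vf$ we have
\[
f\psi=-Y(ff^*)-\operatorname{div}_vW .
\]
By H\"older's inequality, $Y(ff^*)$, $\rho^{-2}ff^*$, $\operatorname{div}_vW$ and $\rho^{-1}W$ belong to $L^1(U)$.

On almost every chord, $ff^*$ has limits at both ends. At a finite end, both factors have limits and one of these is zero. At an infinite end the limit is zero as well, because $\rho^{-2}ff^*$ is integrable and $\rho^2$ grows at most linearly along a line by Lemma \ref{lem:slow}. So $\int_UY(ff^*)=0$. For fixed $(t,x)$ we have $\rho\le\rho(t,x,0)+|v|$. Hence $(1+|v|)^{-1}W\in L^1(\R^d)$ for almost all $(t,x)$, and a cut-off in $v$ gives $\int_U\operatorname{div}_vW=0$. Thus $\int_Uf\psi=0$ for all $\psi$, and $f=0$.
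\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Uniqueness follows from Lemma \ref{lem:energy}. For existence we may assume, by density, that $g\in\Cc^\infty(U_T)$. If $\OO=\R^d$, we take $f=\Gamma g$ and use Theorem \ref{thm:whole}. Otherwise we take $f=Gg$, which vanishes for $t\le0$. Since $p<\frac83$, the value $\gamma=0$ satisfies \eqref{eq:range}. So the previous proof shows that $f\in S^p_0(U_T)$ and gives the bounds for $Yf$ and $\nabla_v^2f$.

Let $y\ne0$. On the union of the $Q_{r_j}(z_j)$ with $r_j^3\ge|y|$, the bound for $f^y-f$ follows by summing the estimates of Proposition \ref{prop:local}. At all other points of $U^y$ we have $\rho+\rho^y\lesssim|y|^{1/3}$, and so
\[
|f^y-f|\lesssim|y|^{\frac23}\big(|\rho^{-2}f|^y+|\rho^{-2}f|\big).
\]
Theorem \ref{thm:hardy} completes the proof.
\end{proof}

\section{Variable coefficients and non-convex domains}\label{sec:pert}
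In this section we perturb Theorem \ref{thm:convex}, first in the operator and then in the domain.

\subsection{Variable coefficients}

\begin{corollary}\label{cor:coeff}
Let $p\in(1,\frac83)$ and let $\OO$ be open and convex. Let $a$, $b$ and $c$ be bounded and measurable on $\R^{1+2d}$. Assume that the matrix $a$ is symmetric and uniformly positive definite, and that
\[
\varpi(r):=\sup_{z}\sup_{[\zeta]<r}|a(z\circ\zeta)-a(z)|\to0\qquad\text{as }r\downarrow0 .
\]
Then $L:=Y-a:\nabla_v^2+b\cdot\nabla_v+c$ is an isomorphism from $S^p_0(U_T)$ onto $L^p(U_T)$.
\end{corollary}
\begin{proof}
Let $f\in S^p_0(U_T)$ and $\lambda\ge0$. Lemma \ref{lem:energy} gives $\lambda\|f\|_p\le\|(K+\lambda)f\|_p$. By Theorem \ref{thm:convex}, the estimate
\begin{equation}\label{eq:lambda}
\|Yf\|_p+\|\nabla_v^2f\|_p+\lambda\|f\|_p\le C\|(L+\lambda)f\|_p
\end{equation}
therefore holds for $L=K$. The substitution $(x,v)\mapsto(a(z_0)^{-1/2}x,a(z_0)^{-1/2}v)$ preserves convexity. So \eqref{eq:lambda} also holds for the operators $Y-a(z_0):\nabla_v^2$, uniformly in $z_0$.

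Fix $0\ne\chi\in\Cc^\infty(Q_1(0))$ and $r\in(0,1)$. We apply the estimate for the frozen operator to $\chi(\delta_{1/r}(z_0^{-1}\circ\,\cdot\,))f$, take $p$-th powers and integrate over $z_0\in\R^{1+2d}$. This gives
\[
\|Yf\|_p+\|\nabla_v^2f\|_p+\lambda\|f\|_p\le C\big(\|(L+\lambda)f\|_p+\varpi(r)\|\nabla_v^2f\|_p+r^{-1}\|\nabla_vf\|_p+r^{-2}\|f\|_p\big)
\]
with $C$ independent of $r$ and $\lambda$. We choose $r$ small, interpolate in $v$ and take $\lambda$ large. This proves \eqref{eq:lambda} for $L$, and uniformly for all convex combinations of $K$ and $L$. Since $L+\lambda=e^{-\lambda t}Le^{\lambda t}$, and likewise for $K$, the method of continuity completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C2}}
Uniqueness is contained in Lemma \ref{lem:energy}. For $\lambda\ge1$ we equip $\mathbb X(\OO):=\{f\in S^p_0(U_T):mf\in L^p(U_T)\}$ with the norm
\[
\|f\|_{(\lambda)}:=\|Yf\|_p+\|\nabla_v^2f\|_p+\lambda\|mf\|_p .
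\]
Interpolation on unit cubes in $v$ gives
\begin{equation}\label{eq:interp}
\|m^{\frac12}\nabla_vf\|_p\lesssim\lambda^{-\frac12}\|f\|_{(\lambda)} .
\end{equation}
For $N\ge1$ put $m_N:=m\wedge N$, so that $|\nabla m_N|\le2m_N$. By Lemma \ref{lem:energy}, the operator $K+\lambda m\colon\mathbb X(\OO)\to L^p(U_T)$ is injective. In Steps 1--3 we show that it is invertible for large $\lambda$, with an inverse bounded uniformly in $\lambda$.

\emph{Step 1: $\OO=\R^d$ or $\OO=\R^d_+$.} Let $g\in L^p(U_T)$. By Corollary \ref{cor:coeff} there is an $f_N\in S^p_0(U_T)$ with $(K+\lambda m_N)f_N=g$. Lemma \ref{lem:energy} with $\omega=m_N^{p-1}$ and $\mu=0$ gives $(\lambda-2(p-1))\|m_Nf_N\|_p\le\|g\|_p$. For $\lambda\ge4p$ it follows that $\lambda\|m_Nf_N\|_p\le2\|g\|_p$ and $\|Kf_N\|_p\le3\|g\|_p$. By Theorem \ref{thm:convex}, a subsequence converges weakly to a solution of $(K+\lambda m)f=g$ with $\|f\|_{(\lambda)}\le C_{d,p}\|g\|_p$.

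\emph{Step 2: $\OO=\{x_1>\phi(\tilde x)\}$ with $\phi\in\Cc^2(\R^{d-1})$ and $\|\nabla\phi\|_\infty\le\eps\le1$.} We use the measure preserving $C^1$-diffeomorphism
\[
(x,v)\mapsto\big((x_1-\phi(\tilde x),\tilde x),\,(v_1-\nabla\phi(\tilde x)\cdot\tilde v,\tilde v)\big).
\]
It turns $Y$ into $Y-(\nabla^2\phi\,\tilde v\cdot\tilde v)\partial_{v_1}$. It turns $\Delta_v$ into $a:\nabla_v^2$ with $|a-\mathrm{Id}|\lesssim\eps$, and $m$ into $(1+O(\eps))m$.

We check that it preserves zero inflow. By Sard's theorem, almost no line is tangent to $\partial\OO$, and almost no line meets $\partial\OO$ at time $0$. So $f$ has zero inflow if and only if $Y(\one_{U_T}f)=\one_{U_T}Yf$ near $\{0\}\times\OO\times\R^d$ and near every lateral boundary point at which $v$ points strictly inwards. The diffeomorphism preserves these sets, and $\partial_{v_1}$ commutes with multiplication by $\one_{U_T}$. Together with \eqref{eq:interp}, this shows that it identifies $\mathbb X(\OO)$ with $\mathbb X(\R^d_+)$.

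By \eqref{eq:interp}, the transformed operator differs from $K+\lambda m$ by an operator of norm at most $C_{d,p}\eps+C_\phi\lambda^{-1/2}$. Step 1 and a Neumann series give the claim if $\eps=\eps(d,p)$ is small and $\lambda$ is large.

\emph{Step 3: bounded $C^2$-domains.} Choose finitely many $\theta_j\in\Cc^\infty(\R^d)$ with $\sum_j\theta_j^2=1$ on $\OO$. We arrange that, near $\operatorname{supp}\theta_j$, the set $\OO$ agrees with $\R^d$ or with a rigid motion of a domain from Step 2. Let $R_j$ be the inverse of $K+\lambda m$ on that model domain. Then $Rg:=\sum_j\theta_jR_j(\theta_jg)$ belongs to $\mathbb X(\OO)$, and
\[
(K+\lambda m)Rg=g+\sum_j(v\cdot\nabla\theta_j)R_j(\theta_jg).
\]
As $|v|\le m$, the last sum has norm at most $C\lambda^{-1}\|g\|_p$. The claim follows for large $\lambda$, and we now fix such a $\lambda$.

\emph{Step 4: removing the potential.} For $s\in[0,1]$ let $A_s:=K+\lambda(m-sm_N)$. The potential is non-negative, so Lemma \ref{lem:energy} with $\omega=1$ and $\mu=1$ gives $\|f\|_p\le C\|A_sf\|_p$ on $\mathbb X(\OO)$. By Step 3,
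\[
\|f\|_{(\lambda)}\le C\|A_0f\|_p\le C_N\|A_sf\|_p .
\]
The method of continuity provides $f_N\in\mathbb X(\OO)$ with $Kf_N+\lambda(m-m_N)f_N=g$. We apply Lemma \ref{lem:energy} with $\omega=m_{N'}^p$ and a large $\mu=\mu(p)$, and let $N'\to\infty$. This gives $\|mf_N\|_p\le C\|mg\|_p$ with $C$ independent of $N$. Hence
\[
\|f_N\|_{(\lambda)}\le C\|g+\lambda m_Nf_N\|_p\le C\|mg\|_p .
\]
Any weak limit point of $(f_N)$ solves $Kf=g$ and satisfies the asserted estimate.\qed

\section{Optimality of the results}\label{sec:sharp}
We prove Theorem \ref{thm:sharp} by blowing up at a boundary point. The two limits that occur are
\[
U_{\rm half}:=(-1,1)\times\R^d_+\times\R^d,\qquad U_{\rm slit}:=\big((-1,1)\times\R^{2d}\big)\setminus\{t=0,\ x_1\le0\}.
\]
The second is what a fast particle sees when it passes a concave part of the boundary.

\subsection{Two model domains}
We use the classical positive solution of $v\,\partial_xH=\partial_v^2H$ on $\R_+\times\R$, see \cite{GJW99,HJV14,DMR22}. In terms of Tricomi's function $\mathcal U$ it is
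\[
H(x,v)=\begin{cases}x^{\frac16}\,\mathcal U\big(-\frac16,\frac23,-\frac{v^3}{9x}\big)&\text{if }v\le0,\\[2pt]
\frac16x^{\frac16}e^{-\frac{v^3}{9x}}\,\mathcal U\big(\frac56,\frac23,\frac{v^3}{9x}\big)&\text{if }v>0.\end{cases}
\]
It is smooth on $([0,\infty)\times\R)\setminus\{0\}$, it satisfies $H(r^3x,rv)=r^{1/2}H(x,v)$, and $H(0,v)=0$ for $v>0$.

\begin{lemma}\label{lem:models}
Let $U=U_{\rm half}$ and $p\in[\frac83,\infty)$, or let $U=U_{\rm slit}$ and $p\in[\frac52,5)$. Then there is a $g\in L^p(U)$ with bounded support for which $Kf=g$ has no solution in $S_0^p(U)$.
\end{lemma}
\begin{proof}
On $U_{\rm half}$ put $u:=H(x_1,v_1)$. The function $\partial_v^2H$ is homogeneous of degree $-\frac32$ and not identically zero. So $Yu=\partial_{v_1}^2u$ is $q$-integrable near the origin if and only if $q<\frac83$.

On $U_{\rm slit}$ let $\Phi$ be the standard normal distribution function. Put $u:=1$ for $t\le0$ and
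\[
u:=\Phi\Big(\frac{x_1-tv_1}{\sqrt{2t^3/3}}\Big)\qquad\text{for }t>0 .
\]
Then $Ku=0$ for $t\ne0$. As $t\downarrow0$, $u$ tends to $1$ on the lines with $x_1-tv_1>0$ and to $0$ on those with $x_1-tv_1<0$. For $j\in\{1,2\}$ and $t>0$ we have
\[
\int_\R|\partial_{v_1}^ju|^q\dd x_1=c_{j,q}\,t^{(3-jq)/2}.
\]
Thus $\partial_{v_1}u$ is locally $q$-integrable for $q<5$, and $\partial_{v_1}^2u$ is $q$-integrable near the origin if and only if $q<\frac52$.

Choose $\chi\in\Cc^\infty((-1,1)\times\R^{2d})$ with $\chi=1$ near the origin and $\partial_{v_1}\chi=0$ for $|v_1|\le1$. In both cases $f_0:=\chi u$ lies in $S^2_0(U)\setminus S^p_0(U)$, while
\[
g:=Kf_0=uK\chi-2\,\partial_{v_1}\chi\,\partial_{v_1}u\in L^p(U).
\]
Suppose that $f\in S^p_0(U)$ solves $Kf=g$. By H\"older's inequality, the function
\[
w:=(1+|x|^2+|v|^2)^{-d}(f-f_0)
\]
belongs to $S^2_0(U)$, and it satisfies $|Kw|\le C(|w|+|\nabla_vw|)$. Lemma \ref{lem:energy} gives $f=f_0$, a contradiction.
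\end{proof}

\begin{lemma}\label{lem:limit}
Let $\Sigma:=(-1,1)\times\R^{2d}$ and $g\in L^p(\Sigma)$ with $p\in(1,\infty)$. Let $U$ and $V_k$ be open subsets of $\Sigma$ of the form $D\times\R^d$ such that $t_{V_k}\to t_U$ almost everywhere in $\Sigma$. Suppose that $Kf_k=g$ has solutions $f_k\in S^p_0(V_k)$ with bounded norms. Then $Kf=g$ has a solution in $S^p_0(U)$.
\end{lemma}
\begin{proof}
Extend $f_k$ and $h_k:=Yf_k$ by zero. Along a subsequence, $h_k$ converges weakly in $L^p(\Sigma)$ to some $h$. Let $Jh$ denote the right-hand side of \eqref{eq:J}, so that $J$ is bounded on $L^p(\Sigma)$. Formula \eqref{eq:J} for $f_k$ and H\"older's inequality give, for $\psi\in L^{p'}(\Sigma)$,
\[
\int_\Sigma|f_k-Jh_k|\,|\psi|\le2\|h_k\|_p\,\big\||t_{V_k}-t_U|^{1/p'}\psi\big\|_{p'}\to0 .
\]
So $f_k\to f:=Jh$ weakly. Extension by zero commutes with $\nabla_v$, and hence also $\nabla_v^2f_k\to\nabla_v^2f$ weakly in $L^p(\Sigma)$. Thus $f\in S^p_0(U)$ and $Yf=h$ in $U$. Since $t_U>0$ on $U$, we have $\one_{V_k}\to1$ almost everywhere in $U$. It remains to pass to the limit in $h_k-\Delta_vf_k=\one_{V_k}g$.
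\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
In \ref{it:sharp2} we may assume that $p<\frac83$, as larger $p$ are covered by \ref{it:sharp1}. Suppose that every right-hand side of the stated type has a solution. By Lemma \ref{lem:energy} and the closed graph theorem, the solutions satisfy
\begin{equation}\label{eq:false}
\|Yf\|_p+\|\nabla_v^2f\|_p\le C\|Kf\|_p .
\end{equation}

After a rigid motion, $\OO$ is given near the origin by $x_1>\phi(\tilde x)$, where $\phi$ is differentiable at $0$ with $\phi(0)=0$ and $\nabla\phi(0)=0$. A $C^2$-domain with non-negative principal curvatures is locally convex and therefore convex. So in case \ref{it:sharp2} we can also arrange that $\phi(se)\le-\kappa s^2$ for small $|s|$, with $\kappa>0$ and a unit vector $e\in\R^{d-1}$. For small $r>0$ put
\[
z_r:=(T/2,0,v_r),\qquad v_r:=\begin{cases}0&\text{in case \ref{it:sharp1}},\\ r^{-1}(0,e)&\text{in case \ref{it:sharp2}},\end{cases}
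\]
and let $V_r:=\{\zeta\in\Sigma:z_r\circ\delta_r\zeta\in U_T\}$.

Let $U=U_{\rm half}$ in case \ref{it:sharp1} and $U=U_{\rm slit}$ in case \ref{it:sharp2}. Take $g$ from Lemma \ref{lem:models} and extend it by zero. Define $g_r$ by $g_r(z_r\circ\delta_r\zeta):=r^{-2}g(\zeta)$. In case \ref{it:sharp1} it is supported in $\{|v|\le1\}$ for small $r$. Let $F_r\in S_0^p(U_T)$ solve $KF_r=g_r$. By uniqueness on a shorter time interval, $F_r=0$ for $t<T/2-r^2$. Hence $f_r(\zeta):=F_r(z_r\circ\delta_r\zeta)$ lies in $S^p_0(V_r)$ and solves $Kf_r=g$. The norms of the $f_r$ are bounded, because \eqref{eq:false} is invariant under left translations and dilations. By Lemmas \ref{lem:models} and \ref{lem:limit}, we reach a contradiction once we show that $t_{V_r}\to t_U$ almost everywhere as $r\downarrow0$.

On a given bounded set of points $\zeta=(s,\xi,\eta)\in\Sigma$ and for small $r$, the set $V_r$ is described by
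\[
\xi_1>\phi_r(s,\tilde\xi):=r^{-3}\phi(r^3\tilde\xi+r^2s\tilde v_r).
\]
In case \ref{it:sharp1}, $\phi_r\to0$ locally uniformly. So the exit times converge whenever $\xi_1\ne0$ and $\eta_1\ne0$.

In case \ref{it:sharp2} we have $|\nabla\phi(\tilde x)|\le C|\tilde x|$ near $0$. On bounded sets this gives
\[
\phi_r(s,\tilde\xi)\le-\kappa s^2/r+Cr,\qquad|\phi_r(0,\tilde\xi)|\le Cr .
\]
Consider a line, restricted to $|s|<1$, and let $c:=\xi_1-s\eta_1$ be its height at time $0$. If $c>0$, it lies in $V_r$ for small $r$. If $c<0$ and $\eps>0$, then for small $r$ it lies in $V_r$ at all times $|s|\ge\eps$ but not at time $0$. So the exit times converge whenever $c\ne0$ and $s\ne0$.

This proves \ref{it:sharp1} and \ref{it:sharp2}. The last assertion follows from \ref{it:sharp2} and Theorem \ref{thm:convex}.\qed

\begin{remark}[The range of weights]\label{rem:range}
On $\OO=\R^d_+$ the estimate of Theorem \ref{thm:hardy} holds only under \eqref{eq:range}. Indeed, let $f_0=\chi H$ and $g=Kf_0$ be as in Lemma \ref{lem:models}. Then $g$ is bounded with bounded support. Since $f_0\in\mathbb S^2_0$, Theorem \ref{thm:weighted} gives $f_0=Gg$. For $\gamma=\frac32p-4$ we have $\|g\|_{p,\gamma}<\infty$. But $\|\rho^{-2}f_0\|_{p,\gamma}=\infty$, because $H^p\rho^{\gamma-2p}$ is homogeneous of degree $-4$. By the duality in the proof of Theorem \ref{thm:weighted}, the estimate also fails for $\gamma=\frac92p-4$. By interpolation with change of weights, the admissible $\gamma$ form an interval, which must therefore be \eqref{eq:range}.
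\end{remark}

\end{document}
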